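\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{ntt}[equation]{}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\laz}{\mathbb{L}}
\newcommand{\ta}{\mathbb{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Mot}{\mathcal{M}}
\newcommand{\HZ}{\mathrm{H}\zz}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\BP}[1]{BP\langle #1\rangle}
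\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cell}{Cell}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}

\title[Morava motives and invariants]{Splitting of Morava motives and cohomological invariants of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a rationally split direct summand of the motive of a projective homogeneous variety, or the motive of any generically split variety, over a field of characteristic $0$. For all primes and all $n$ we prove that the Morava $K(n)$-motive of $M$ is split if and only if $M$ has no non-zero cohomological invariants of degree at most $n+1$. We compute the invariants of the lowest degree by an exact sequence and show that they index the invertible summands of the first non-split Morava motive. We also show that the corresponding conjecture of Lavrenov and Sechin for all geometrically split motives is false.
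\end{abstract}

\maketitle

\section{Introduction}

Panin's computation of the $K$-theory of twisted flag varieties \cite{Pa94} shows that the Tits algebras of a group $G$ of inner type are trivial exactly when the $K^0$-motive of its variety $X$ of Borel subgroups is a sum of Tate motives. Semenov found in \cite{Se14} that the Morava $K$-theories continue this pattern. If $G$ is simple with trivial Tits algebras, the $K(2)$-motive of $X$ splits iff the Rost invariant vanishes. For a group of type $\mathrm{E}_8$ with trivial Rost invariant and $p=2$, the $K(4)$-motive detects an invariant of degree $5$. The proof goes through the Dynkin types and uses invariants which were known beforehand.

Sechin and Semenov \cite{SS21} then proposed a \emph{guiding principle}: for any projective homogeneous variety, splitting of the $K(n)$-motive should mean that all cohomological invariants of degree at most $n+1$ vanish. Lavrenov and Sechin proved that splitting implies vanishing, for groups of inner type over fields with enough roots of unity \cite[Thm.~8.3]{LS25}. For $p=2$ they attached invertible $K(n)$-motives to the classes in $H^{n+1}(F,\zz/2)$. They also conjectured the following strong converse, for all primes. If a Chow motive splits over $\Fb$ and its $K(m)$-motives split for $m<n$, then its $K(n)$-motive is a sum of invertible motives attached to cohomology classes of degree $n+1$. The cases confirmed in \cite{LS25} are projective homogeneous varieties for $n=1$, quadrics, summands of quadrics for $n\le3$, and some motives coming from exceptional groups.

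In this article we prove both directions of the guiding principle for all $p$ and $n$ (Theorem~\ref{main}). The theorem covers the direct summands of projective homogeneous varieties, of inner or outer type, and all generically split varieties, with or without a group action. We use no classification of algebraic groups and make no assumption on roots of unity.

The proof constructs the invariants. If $X$ is generically split and its $K(n-1)$-motive is split, we obtain an exact sequence
\begin{multline*}
0\to\BP{n-1}^{b}(X)\to\BP{n-1}^{b}(X_{\Fb})\\
\to H^{n+1}(F,\qq_p/\zz_p(n))\to H^{n+1}(F(X),\qq_p/\zz_p(n)),
\end{multline*}
where $b=\frac{p^n-1}{p-1}$ and $\BP{n-1}$ is the truncated Brown--Peterson theory. The $K(n)$-motive of $X$ splits iff the middle arrow is zero. For $n=1$ this is the Picard--Brauer sequence, which produces the Tits algebras. For $n=2$ it produces the Rost invariant.

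For the same motives we prove the decomposition predicted by Lavrenov and Sechin, in the following form. With coefficients in $\overline{\ff}_p$, the first non-split Morava motive is a sum of invertible motives $\LL_\alpha$, where $\LL_\alpha$ is multiplicative in the invariant $\alpha$ and has the same splitting fields as $\alpha$. In its full generality, however, their conjecture is false. Theorem~\ref{counter} gives a counterexample for $p=2$ and $n=1$ in the square of a del Pezzo surface over $\cc((t))$.

We build on several earlier ideas. The Hopf algebra of Section~\ref{sec:group} generalizes the one which Petrov, Semenov and Zainoulline attach to a torsor \cite{PSZ08}, \cite{PS21}. The passage from a motive to Galois cohomology through a \v{C}ech simplicial scheme comes from Voevodsky's work \cite{Vo11}; it was used for binary motives and special correspondences in \cite{IV00} and \cite{Se16}. Section~\ref{sec:sym} relies on Vishik's symmetric operations \cite{Vi16}, and the argument there resembles Browder's implication theorem for finite $H$-spaces \cite{Br61}. Projective homogeneous varieties are reduced to the generically split case by Karpenko's theory of upper motives \cite{Ka10}, \cite{Ka13}.

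\section{Definitions and notation}

We fix a prime $p$ and a field $F$ of characteristic $0$ with algebraic closure $\Fb$. Varieties are quasi-projective. The Chow groups $\CH$, the algebraic cobordism $\Omega$ and the Lazard ring $\laz$ are localized at $p$. We put
$$b_n=1+p+\dots+p^{n-1},\qquad H^j(F)=H^j_{\mathrm{et}}(F,\qq_p/\zz_p(j-1)).$$

\begin{ntt}[Cohomology theories]\label{theories}
By a \emph{theory} we mean $A=\Omega\otimes_\laz A(F)$ for an $\laz$-algebra $A(F)$, graded or not. Choose polynomial generators $x_i$ of $\laz$ of degree $-i$ such that $v_m=x_{p^m-1}$ maps to the Hazewinkel generator of $BP$ and the other $x_i$ map to zero. Put $v_0=p$ and $I_n=(v_0,\dots,v_{n-1})$. The ideal $I_n$ defines the locus in $\Spec\laz$ where the formal group law has height at least $n$.

The theories $\BP{n}$ and $K(n)$ have the coefficient rings $\zz_{(p)}[v_1,\dots,v_n]$ and $\zz_{(p)}[v_n^{\pm1}]$, and $K(0)=\CH\otimes\qq$. The ungraded theory $\Kb(n)$ is obtained from $K(n)$ by the homomorphism to $\overline{\ff}_p$ with $v_n\mapsto1$.

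We use the following facts from \cite{LM}. Let $Y$ and $Y'$ be smooth, with $Y$ irreducible.
\begin{itemize}
\item (Localization.) A class in $A(Y\times Y')$ which vanishes over the generic point of $Y$ is a sum of push-forwards from varieties $Z\times Y'$, where $Z$ is smooth, projective over $Y$, and $\dim Z<\dim Y$.
\item The ideal $A^+(Y)$ of classes vanishing at the generic point is nilpotent. It is spanned over $A(F)$ by cobordism classes of positive codimension.
\item $\Omega_0(Y)=\CH_0(Y)$.
\end{itemize}
\end{ntt}

\begin{ntt}[Motives]\label{motives}
We write $\Mot(X)$ for the motive of $X$ and $\ta(i)$ for the Tate motives. In an ungraded theory all correspondences are morphisms, so $\ta(i)\simeq\ta$. A motive is \emph{split} if it is a finite sum of Tate motives. A Chow motive lifts to an $\Omega$-motive, uniquely up to isomorphism \cite[Section~2]{VY07}. Thus it has an $A$-motive for every $A$, which we denote by the same letter. Classes defined over $F$ are called \emph{rational}.

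We use the following standard criterion. Suppose that $M_L$ is split, all classes in $A(M_L)$ and $A(M_L^\vee)$ are rational, and the kernel of $\End(M)\to\End(M_L)$ is a nil ideal. Then $M$ is split. The last hypothesis (Rost nilpotence) holds for Chow motives of projective homogeneous varieties \cite[Section~8]{CGM05}.

A smooth projective variety $X$ is \emph{$A$-isotropic} if the push-forward $A(X)\to A(F)$ is surjective. Equivalently, its $A$-motive has a Tate summand.
\end{ntt}

\begin{dfn}
Let $X$ be smooth, projective and geometrically irreducible. A direct summand $N=(X,\pi)$ of its Chow motive is a \emph{generically split upper motive} if $\CH^0(N)\ne0$ and $N_{F(X)}$ is split. The variety $X$ is \emph{generically split} if $\Mot(X)_{F(X)}$ is split.
\end{dfn}

\begin{dfn}
A \emph{cohomological invariant} of degree $j$ of a Chow motive $M$ is a class in $H^j(F)$ which vanishes over every field extension that splits $M$. These classes form a group $\kappa^j(M)$.
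\end{dfn}

If $N=(X,\pi)$ is a generically split upper motive, then $X$ has a zero-cycle of degree prime to $p$ over every field which splits $N$. By specialization and transfer,
$$\kappa^j(N)=\kappa^j(X):=\Ker\big(H^j(F)\to H^j(F(X))\big).$$

\begin{ntt}[Rost motives]\label{rost}
Let $\mu_p\subset F$, $n\ge1$, and let $\beta\in H^{n+1}(F)$ be a non-zero symbol modulo $p$. There is a norm variety $X_\beta$ of dimension $p^n-1$ carrying a generically split upper motive $R_\beta$. For an extension $L/F$ the following are equivalent: $\beta_L=0$; the variety $X_\beta$ has a zero-cycle of degree prime to $p$ over $L$; the motive $(R_\beta)_L$ is split. In this case $(R_\beta)_L\simeq\bigoplus_{i=0}^{p-1}\ta(ib_n)$; see \cite{Ro07}, \cite{Vo11}, \cite{KM13}. The group $\kappa^{n+1}(X_\beta)$ is killed by $p$, and it is generated by $\beta$ \cite[Thm.~2.1]{MS10}.
\end{ntt}

\section{The group scheme of a generically split motive}\label{sec:group}

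In Sections~\ref{sec:group}--\ref{sec:inv} we fix a generically split upper motive $N=(X,\pi)$ and put $K=F(X)$. Let $\eta\in X(K)$ be the generic point and $z=\pi_*\eta$. For every extension $L/K$ the group $\CH_0(N_L)$ is dual to $\CH^0(N_L)=\zz_{(p)}$. Hence $z$ is a zero-cycle of degree $1$, and
\begin{equation}\label{point}
\pi_*z'=\deg(z')\,z_L\quad\text{for all zero-cycles $z'$ on $X_L$}.
\end{equation}
Let $A$ be a theory. Lemma~\ref{const} and Proposition~\ref{hopf} use only \eqref{point} and the splitting of the $A$-motive $N_K$.

\begin{ntt}[Constant classes]
For a smooth variety $Y$ over $F$ let $\rho\colon A(X\times Y)\to A(Y_K)$ be the restriction to the generic fibre. It is surjective. Call a class in $A(Y_K)$ \emph{constant} if its images under the two natural embeddings $K\to F(X\times X)$ coincide. The constant classes form a subalgebra $A^c(Y)$. It contains the rational classes and is stable under all operations, that is, under all maps commuting with pull-backs.
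\end{ntt}

\begin{lem}\label{const}
Let $M$ be an $A$-motive over $F$ such that $M_K$ is split.
\begin{enumerate}
\item The rule $\tau(\rho y)=\rho(\pi^*y)$ defines a projector $\tau$ of $A(Y_K)$ onto $A^c(Y)$, which commutes with push-forwards in $Y$. In particular, $\rho$ maps $A(N\otimes Y)$ onto $A^c(Y)$.
\item All classes in $A(M_K)$ are constant.
\item $M$ is split as a relative motive over $X$. Thus, for a smooth $Y$ with a morphism to $X$, any lifts to $A(X\otimes M)$ of a basis of $A(M_K)$ give an $A(Y)$-basis of $A(Y\otimes M)$.
\item If $M$ is a summand of $\Mot(X)$, or if $X$ is $A$-isotropic, then the kernel of $\End(M)\to\End(M_K)$ is nil.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A class $y\in A(X\times Y)$ has a value $y(z')\in A(Y_L)$ at every zero-cycle $z'$ on $X_L$, and $(\pi^*y)(z')=y(\pi_*z')$. By \eqref{point} the class $\rho(\pi^*y)=y(z)$ is constant. If $\rho y$ is constant, then $y_K-1\times\rho y$ vanishes over a dense open subset of $X_K$. Moving $z$ into this subset, we get $y(z)=\rho y$. This applies in particular when $\rho y=0$, so $\tau$ is well defined.

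(2) By specialization $M_{\Fb}$ is split. The groups $A(M_K)$ and $A(M_{F(X\times X)})$ are identified with $A(M_{\Fb})$ through $\Fb(X)$ and $\Fb(X\times X)$. Both embeddings respect these identifications.

(3) We follow \cite[Prop.~3.1]{VZ08} and \cite[Prop.~3.3]{LS25}. Lift an isomorphism of $M_K$ with a split motive $T$, and its inverse, to morphisms $f\colon M\to T$ and $f'\colon T\to M$ over $X$. As $A^+(X)$ is nilpotent, we may assume $ff'=1$. The projector $\epsilon=1-f'f$ vanishes at $\eta$. Moving zero-cycles, we see that it vanishes at every field-valued point of $X$. For $y\in A(Y\otimes M)$ localization gives $\epsilon y=\sum i_*y_Z$ with $\dim Z<\dim Y$. Then $\epsilon y=\sum i_*\epsilon y_Z=0$ by induction on $\dim Y$. By Manin's identity principle $\epsilon=0$.

(4) If $\varphi_K=0$, then over $X$ the endomorphism $\varphi$ is a matrix with entries in $A^+(X)$. So $\varphi\otimes\id_{\Mot(X)}$ is nilpotent. In both cases the projection $M\otimes\Mot(X)\to M$ has a section, so $\varphi$ is nilpotent.
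\end{proof}

Put $A(K^{\otimes(m+1)})=\varinjlim A(U^{m+1})$, where $U$ runs over the dense open subsets of $X$. We number the factors from $0$ to $m$. Let $q\colon A(X_K)\to A(K^{\otimes2})$ be the restriction, where the base field $K$ is the factor number $0$. Put
$$V=A(N_K),\qquad \HH=\HH_A=q(V).$$
Restriction to the diagonal gives an augmentation $\HH_A\to A(F)$. We denote its kernel by $J_A$.

\begin{prop}\label{hopf}
\begin{enumerate}
\item $\HH=q(A^c(X))$. Thus $\HH$ is a subalgebra stable under all operations. The kernel of $q|_V$ lies in $A^+(X)V$ and equals $\pi^*(A^+(X)V)$. In particular, $\HH_A=\HH_\Omega\otimes_\laz A(F)$.
\item The map $\HH^{\otimes m}\to A(K^{\otimes(m+1)})$ given by $\pr_{01}^*,\pr_{12}^*,\dots,\pr_{m-1,m}^*$ is a split injection of $A(F)$-modules. Under this identification $\HH$ is a Hopf algebra with iterated coproduct $\pr_{0m}^*$, and $J_A$ is nilpotent.
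\item $M\mapsto A(M_K)$ is a tensor functor from the $A$-motives split by $K$ to the representations of $\GG_A=\Spec\HH_A$. The matrix coefficients of $N$ span $\HH$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemma~\ref{const}(1),(2) a basis of $V$ lifts to classes $e_i\in A(N\otimes N)$. For a smooth $Y\to X$ they form an $A(Y)$-basis of $A(Y\otimes N)$. The restriction of $e_i$ to the generic point of the second factor lies in $V$. So Lemma~\ref{const}(1) gives
\begin{equation}\label{gen}
A^c(Y)=A(Y)\cdot V.
\end{equation}
Since $q$ maps $A(X)$ onto $A(F)$, we get $\HH=q(A^c(X))$.

Let $y\in V$ and $q(y)=0$. By localization $y=\sum i_*y_Z$, where $y_Z\in A(Z_K)$, the morphisms $i\colon Z\to X$ are defined over $F$, and $\dim Z<\dim X$. Applying $\tau$, we may assume that the $y_Z$ are constant. By \eqref{gen} and the projection formula $y\in A^+(X)V$. As $y=\pi^*y$, also $y\in\pi^*(A^+(X)V)$. Next, Lemma~\ref{const}(1) with the two factors interchanged shows that
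\begin{equation}\label{qpi}
q(y)=0\ \Longrightarrow\ q(\pi^*y)=0\qquad\text{for all }y\in A(X_K).
\end{equation}
Hence $q$ kills $\pi^*(A^+(X)V)$.

(2), (3) Consider first the map $s\colon\HH^{\otimes m}\to A(K^{\otimes(m+1)})$ given by $\pr_{01}^*,\dots,\pr_{0m}^*$. The restriction $A(X^m_K)\to A(K^{\otimes(m+1)})$ is surjective. Its kernel is spanned by push-forwards from $(X^{m-1}\times Z)_K$, with $Z$ as above, and by their images under permutations. The projector $(\pi^*)^{\otimes m}$ sends such a push-forward to $V^{\otimes(m-1)}\otimes\pi^*i_*A(Z_K)$. By \eqref{qpi} this has zero image in $\HH^{\otimes m}$. So $(\pi^*)^{\otimes m}$ induces a left inverse of $s$.

Let $M_K$ be split, and let $e$ be an $A(X)$-basis of $A(X\otimes M)$, written as a column. Define a matrix $g$ over $A(X\times X)$ by $\pr_0^*e=g\cdot\pr_1^*e$. Over the generic point of the factor $0$ both bases are constant, and therefore so is $g$. Thus $g$ gives a matrix $g_M$ over $\HH$. It satisfies
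$$\pr_{02}^*g_M=\pr_{01}^*g_M\cdot\pr_{12}^*g_M,\qquad g_M\equiv1\bmod J_A.$$
The ideal $J_A$ lies in the image of $A^+(X\times X)$. So it is nilpotent and $g_M$ is invertible.

Take $M=N$ and pull back the identity $1\times\rho(e)=g\cdot e$ along the diagonal of $X_K$. This expresses a basis of $V$ through the entries of $g$, with coefficients in $A(X)$. Hence the entries of $g_N$ span $\HH$, and $g_N$ embeds $\Spec\HH$ into $\GL_r$, $r=\rk N$, as a closed subscheme containing $1$. The formula $\pr_{12}^*g_N=(\pr_{01}^*g_N)^{-1}\pr_{02}^*g_N$ and the injectivity of $s$ show that this subscheme is stable under $(a,a')\mapsto a^{-1}a'$. So it is a subgroup $\GG_A$. The map in (2) is the composite of $s$ with the automorphism $(a_1,a_2,\dots)\mapsto(a_1,a_1^{-1}a_2,\dots)$ of $\GG_A^m$. This proves (2).

Finally, each $g_M$ is a representation of $\GG_A$. Its construction is compatible with morphisms and tensor products.
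\end{proof}

Let $C_A$ be the cokernel of $A(N)\to A(N_K)$. Since $q(\pi^*1)=1$, the proposition gives
\begin{equation}\label{CJ}
J_A\simeq\HH_A/A(F)=C_A/\pi^*(A^+(X)V).
\end{equation}

\begin{lem}\label{splitcrit}
The following are equivalent: {\rm(a)} $J_A=0$; {\rm(b)} $C_A=0$; {\rm(c)} the $A$-motive $N$ is split; {\rm(d)} every $A$-motive split by $K$ is split over $F$.
\end{lem}
\begin{proof}
Clearly (d)$\Rightarrow$(c)$\Rightarrow$(b)$\Rightarrow$(a). Assume (a). By Proposition~\ref{hopf}(1) and \eqref{gen}, every class in $A^c(X)$ is rational modulo $A^+(X)A^c(X)$. As $A^+(X)$ is nilpotent, all classes in $A^c(X)$ are rational. This group contains $A(N_K)$ and $A(N_K^\vee)$, so (c) follows from Lemma~\ref{const}(4).

Assume (c) and let $M_K$ be split. Then $A(N)\otimes A(M)=A(N\otimes M)$ maps onto $A(M_K)$. So all classes in $A(M_K)$ are rational, and likewise for $M^\vee$. Since $X$ is $A$-isotropic, Lemma~\ref{const}(4) gives (d).
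\end{proof}

\begin{ntt}[The height]\label{height}
Put $J=J_\Omega$. This is a finitely generated graded $\laz$-module. Let $k$ be a field over $\laz$. Formal group laws of the same height over an algebraically closed field are isomorphic, by Lazard's theorem. Such an isomorphism identifies the corresponding theories as presheaves of rings \cite[Section~6]{Vi19}. The description $\HH=q(A^c(X))$ uses only pull-backs. Hence the vanishing of $J\otimes_\laz k$ depends only on the height of $k$.

Let $h=h(N)$ be the least finite height at which $J\otimes_\laz k\ne0$, and let $h=\infty$ if there is none. Finite group schemes in characteristic $0$ are reduced, so $h\ge1$. The support of $J$ is closed, so for finite $h$ it is the locus defined by $I_h$. By Lemma~\ref{splitcrit},
\begin{equation}\label{hsplit}
\text{the $K(n)$-motive $N$ is split}\iff n<h.
\end{equation}
In the same way $N$ is split for the theory $\Omega[v_i^{-1}]$ whenever $0\le i<h$. Note that $h$ does not decrease under field extensions.
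\end{ntt}

\section{Construction of higher cohomological invariants}\label{sec:seq}

\begin{ntt}[Cellular modules]\label{cell}
Let $MGL$ be the $p$-local algebraic cobordism spectrum. For an $MGL$-module $D$ let $D^j$ be the spectrum of module maps $MGL\to\Sigma^{2j,j}D$. We call $D$ \emph{connective} if all $D^j$ are connective. By \cite{Le09} the $\Omega$-motives embed into the $MGL$-modules. The dual $N^\vee$ is connective, and $\pi_0(N^\vee)^j=\Omega^j(N)$.

Coning off generators of $\laz$ gives modules $\BP{m}$ with $\BP{m}/v_m=\BP{m-1}$. The module $N^\vee\otimes\BP{m}$ is connective, with $\pi_0=\BP{m}(N)$. By \cite{Ho15} the module $\BP{0}$ is the $p$-local motivic cohomology spectrum $\HZ$. Modules over $\HZ$ are Voevodsky's motives \cite{RO08}.

Let $\Cell D\to D$ be the cellular approximation \cite{DI05}. Here $\Cell D$ is built from the modules $\Sigma^{a,j}MGL$, and $(\Cell D)^j=D^j$ for all $j$. The functor $\Cell$ commutes with colimits and twists. We need two remarks on base change.

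(a) \emph{If $D$ is connective, then $(\Cell D)_K$ is connective and has the same groups $\pi_0$.} Indeed, $\Cell D$ can be built from cells $\Sigma^{2j+s,j}MGL$ with $s\ge0$. The cells with $s=0,1$ give a presentation of $\pi_0$ by a matrix over $\laz$, which does not change over $K$.

(b) \emph{If $D$ is an $\HZ$-module with $D^j=0$ for $j<w$, then $D^j=((\Cell D)_K)^j$ for $j\le w$.} Indeed, $\Cell D$ is built from shifts of $\Sigma^{-2i,-i}\HZ$ with $i\ge w$. The motivic cohomology of a field in weights $\le0$ does not depend on the field.
\end{ntt}

\begin{ntt}[The simplicial scheme]\label{cech}
Let $\XX$ be the motive of the \v{C}ech simplicial scheme of $X$, and let $\widetilde\XX$ be the cone of $\XX\to\ta$. Write $\widetilde H^{i,w}$ for the motivic cohomology of $\widetilde\XX$ with coefficients $\zz_{(p)}$. These are torsion groups. The norm residue theorem gives
\begin{equation}\label{BL}
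\widetilde H^{i,w}=0\ \text{ for }i\le w+2,\qquad\widetilde H^{w+3,w}=\kappa^{w+1}(X);
\end{equation}
see \cite[Section~6]{Vo11} and \cite[Section~2]{Ro07}.

\emph{The cone of the natural map $N\to\XX$ is a finite extension of shifts of the motives $\XX(i)$ with $i\ge1$.} We recall the standard argument. Let $N'$ satisfy $N'\otimes\XX=N'$, and let its pull-back to $X$ be a finite sum of pure Tate motives with twists $\ge i$. By Lemma~\ref{const}(3) this holds for $N$ with $i=0$. The groups $H^{a,i}(N'\otimes X^{s+1})$ vanish for $a\ne2i$. For $a=2i$ they form the constant cosimplicial group $H^{2i,i}(N'_{\Fb})$. Hence $H^{2i,i}(N')=H^{2i,i}(N'_{\Fb})$. A basis of this group defines a map $N'\to\XX(i)[2i]^{\oplus m}$, whose fibre satisfies the same assumption with $i+1$. After finitely many steps the fibre vanishes over $X$, and is therefore zero.
\end{ntt}

\begin{prop}\label{seq}
Let $n$ be an integer with $1\le n\le h$. Put $B=\BP{n-1}$ and $b=b_n$. Then $\kappa^j(X)=0$ for $j\le n$, the map $B^j(N)\to B^j(N_K)$ is bijective for $j<b$, and there is an exact sequence
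\begin{equation}\label{mainseq}
0\to B^b(N)\to B^b(N_K)\xrightarrow{\partial}H^{n+1}(F)\to H^{n+1}(K).
\end{equation}
The map $\partial$ commutes with extensions of $F$. It also commutes with the pull-back along $N\otimes N'\to N$, if $N'$ is another generically split upper motive of height at least $n$.
\end{prop}
\begin{proof}
For an $MGL$-module $D$ let $Q(D)$ be the cone of $(\Cell D)_K\to D_K$. The functor $Q$ commutes with colimits and twists and kills cellular modules. Put $Q_m=Q(N^\vee\otimes\BP{m})$. By \ref{cell}(a) the module $Q_{n-1}$ is connective, and we have exact sequences
\begin{equation}\label{les}
\pi_1Q_{n-1}^j\to B^j(N)\to B^j(N_K)\to\pi_0Q_{n-1}^j\to0.
\end{equation}

Let $Z=\underline{\Hom}(\widetilde\XX,\HZ)$, so that $\pi_sZ^j=\widetilde H^{2j-s,j}$. Suppose that $Z^j=0$ for all $j<w$. This is true for $w=0$. We compute the lowest weight of $Q_{n-1}$.

The pull-back of $Z$ to $X$ is zero, so $Z_K=0$. Since $\HZ$ is cellular, the triangle $Z\to\HZ\to\underline{\Hom}(\XX,\HZ)$ gives
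$$Q(\underline{\Hom}(\XX,\HZ))=\Sigma^2(\Cell Z)_K.$$
By \ref{cell}(b) this module vanishes in weights $<w$ and equals $\Sigma^2Z^w$ in weight $w$. The layers $\XX(i)$ of $N$ with $i\ge1$ therefore contribute nothing in weights $\le w$. Thus
$$Q_0^j=0\ \text{ for }j<w,\qquad Q_0^w=\Sigma^2Z^w.$$

Let $1\le m<n$ and $d_m=p^m-1$. The motive $N$ is split for $\Omega[v_m^{-1}]$. So multiplication by some power of $v_m$ on $N^\vee$ factors through a cellular module, and $v_m$ is nilpotent on $Q_m$. Consider the triangles
$$Q_m^{j+d_m}\xrightarrow{v_m}Q_m^j\to Q_{m-1}^j.$$
Suppose that $Q_{m-1}^j=0$ for $j<w'$. For $j<w'+d_m$ all maps in the chain $Q_m^j\to Q_m^{j-d_m}\to\cdots$ are equivalences, so $Q_m^j=0$ by nilpotence. The triangle with $j=w'$ then gives $Q_m^{w'+d_m}=\Sigma^{-1}Q_{m-1}^{w'}$.

Since $d_1+\dots+d_{n-1}=b-n$, we conclude that $Q_{n-1}^j=0$ for $j<w+b-n$, and
\begin{equation}\label{lowest}
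\pi_sQ_{n-1}^{w+b-n}=\pi_{s+n-3}Z^w=\widetilde H^{2w-n+3-s,\,w}.
\end{equation}
The left side vanishes for $s<0$. Hence $\widetilde H^{i,w}=0$ for $i>2w-n+3$. If $w<n$, then $2w-n+3\le w+2$, and \eqref{BL} gives $Z^w=0$.

By induction on $w$ we get $Z^j=0$ for all $j<n$. In particular $\kappa^j(X)=0$ for $j\le n$. Now take $w=n$. Then $Q_{n-1}^j=0$ for $j<b$. By \eqref{lowest} and \eqref{BL} we have $\pi_0Q_{n-1}^b=\kappa^{n+1}(X)$ and $\pi_1Q_{n-1}^b=0$. It remains to apply \eqref{les}.

The identification of $\pi_0Q^b_{n-1}$ with $\kappa^{n+1}(X)$ is induced by $N\to\XX\to\ta$ and by the boundary maps for $v_1,\dots,v_{n-1}$. This gives the naturality of $\partial$.
\end{proof}

\begin{cor}\label{finite}
Under the same assumptions $\kappa^{n+1}(X)$ is finite, and the map $\kappa^{n+1}(X)\to\kappa^{n+1}(X_L)$ is surjective for every $L/F$. Moreover, $J_B^j=0$ for $j<b$, and
$$J_B^b=C_B^b=\kappa^{n+1}(X).$$
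In particular, $J$ is generated over $\laz$ by elements of degree at least $b$.
\end{cor}
\begin{proof}
The $\zz_{(p)}$-module $B^b(N_K)$ is finitely generated and does not change under field extensions. This gives the first sentence. In degree $b$ the group $B^+(X)V$ is spanned by products $ay$ with $a$ rational and $\deg y<b$. These products are rational, so \eqref{CJ} gives the second sentence. The last one follows because $J_{\CH}=J/\laz^{<0}J$ is a quotient of $J_B$.
\end{proof}

\section{Symmetric operations}\label{sec:sym}

\begin{ntt}[The total power operation]
Put $\gamma(x)=x\prod_{i=1}^{p-1}(x+_\Omega[i](t))$ and $\langle p\rangle=[p](t)/t$. Let $St\colon\Omega\to\Omega((t))$ be the multiplicative operation which acts on first Chern classes by $\gamma$. On $\Omega^j$ it equals $\gamma'(0)^j$ times a specialization of the total Landweber--Novikov operation. The series $\gamma'(0)$ is $t^{p-1}$ times a unit.

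Vishik \cite[Section~7]{Vi16} constructs an operation $\Phi\colon\Omega\to\Omega[t^{-1}]$ such that
$$P(y):=St(y)+\langle p\rangle\Phi(y)$$
lies in $\Omega[[t]]$ and is congruent to $y^p$ modulo $t$. With $\deg t=1$, these operations multiply degrees by $p$. One has $\Phi(y+y')=\Phi(y)+\Phi(y')+\frac1p((y+y')^p-y^p-y'^p)$. This formula also extends $\Phi$ from integral to $p$-local classes. Further, $\Phi(yy')$ is the part of non-positive degree in $t$ of
$$\Phi(y)St(y')+St(y)\Phi(y')+\langle p\rangle\Phi(y)\Phi(y').$$
For homogeneous classes we obtain the following properties.
\begin{itemize}
\item[(P1)] $P(yy')\equiv P(y)P(y')$ modulo $[p](t)$.
\item[(P2)] $P(\sum y_i)=\sum P(y_i)+\langle p\rangle\cdot\frac1p\big((\sum y_i)^p-\sum y_i^p\big)$.
\item[(P3)] If $\deg y=j>0$, then $P(y)-\gamma'(0)^jy$ is an $\laz((t))$-linear combination of classes of degree $>j$ obtained from $y$ by operations.
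\end{itemize}
All operations occurring here vanish on $0$. By Proposition~\ref{hopf}(1) they preserve $J$.
\end{ntt}

\begin{prop}\label{lie}
Let $n$ be an integer with $1\le n\le h$, and put $b=b_n$.
\begin{enumerate}
\item If $J_{\CH}^b=0$, in particular if $\kappa^{n+1}(X)=0$, then $n<h$.
\item The group scheme $\GG_{\Kb(n)}$ is diagonalizable.
\end{enumerate}
\end{prop}
\begin{proof}
Put $d=p^n-1=(p-1)b$. Let $k$ be $\ff_p$ or $\overline\ff_p$, with the formal group law of $K(n)$ and $v_n=1$. Then $k[[t]]/[p](t)=k[t]/t^{d+1}$, and $\langle p\rangle=t^d$ in this ring.

The Lie algebra $\mathfrak g$ of $\Spec(\HH_\Omega\otimes k)$ consists of the $\laz$-linear maps $\xi\colon\HH_\Omega\to k$ which kill $1$ and $J^2$. Its $p$-th power map is $\xi^{[p]}=\xi^{\otimes p}\circ\Delta$, where $\Delta\colon\HH_\Omega\to\HH_\Omega^{\otimes p}$ is the iterated coproduct. By Proposition~\ref{hopf}(2) we may extend $\xi^{\otimes m}$ linearly to $\Omega(K^{\otimes(m+1)})$ and apply it to (P1) and (P2). For $m=1$ we get an additive map
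$$\xi P\colon J\to k[t]/t^{d+1}$$
which kills $J^2$ and satisfies $\xi P(ay)=P(a)\,\xi P(y)$ for homogeneous $a\in\laz$.

Let $y\in J$ be homogeneous, and let $\sum y_1\otimes\dots\otimes y_p$ be the component of $\Delta y$ in $J^{\otimes p}$. We claim that
\begin{equation}\label{key}
\xi^{[p]}P(y)=\sum\xi P(y_1)\cdots\xi P(y_p)-\xi(y)^p\,t^d.
\end{equation}
Indeed, $\Delta=\pr_{0p}^*$ commutes with $P$. Write $\Delta y$ as the sum of the $p$ terms $1\otimes\dots\otimes y\otimes\dots\otimes1$ and of decomposable tensors with at least two factors in $J$ and the other factors equal to $1$. Apply (P2) and then $\xi^{\otimes p}$. By (P1) the first part of (P2) gives the sum in \eqref{key}. The second part is $t^d$ times a form of degree $p$ in the summands of $\Delta y$. A monomial of this form survives under $\xi^{\otimes p}$ only if it has exactly one factor from $J$ in each of the $p$ places. The only such monomial is the product of the first $p$ terms. Its coefficient is $(p-1)!=-1$. This proves \eqref{key}.

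For $\xi\ne0$ let $|\xi|$ be the largest $j$ with $\xi(J^j)\ne0$. By Corollary~\ref{finite} we have $|\xi|\ge b$. Let $e(\xi)$ be the least exponent of $t$ occurring in the values of $\xi P$, with $e(\xi)=\infty$ if $\xi P=0$. Suppose that $e(\xi)$ is finite. As $P(a)\equiv a^p$ modulo $t$, the coefficient of $t^{e(\xi)}$ in $\xi P(y)$ equals $\xi'(y)^p$ for a non-zero $\xi'\in\mathfrak g$. If $y\in J^j$ and $j\ge|\xi|$, then $\xi P(y)$ is divisible by $t^{(p-1)j}$ by (P3). Consequently,
\begin{equation}\label{descent}
e(\xi)<(p-1)|\xi|\ \Longrightarrow\ |\xi'|<|\xi|.
\end{equation}

(1) Take $k=\ff_p$ and suppose that $\mathfrak g\ne0$. Choose $\xi\ne0$ with minimal $|\xi|$. By assumption $J$ is generated in degrees $>b$, so $(p-1)|\xi|>d$. Now \eqref{descent} forces $\xi P=0$.

Let $\mathfrak s$ be the finite set of all $\zeta\in\mathfrak g$ with $p\,e(\zeta)>d$. It contains $\xi$. For $\zeta\in\mathfrak s$ formula \eqref{key} reads
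$$\zeta^{[p]}P(y)=-\zeta(y)^pt^d.$$
So $\zeta\mapsto\zeta^{[p]}$ maps $\mathfrak s$ injectively, hence bijectively, to itself. Write $\xi=\zeta^{[p]}$. Then $\xi P=0$ gives $\zeta=0$, a contradiction. Thus $\mathfrak g=0$. Since $J$ is nilpotent, $J\otimes_\laz k=0$, and so $n<h$.

(2) Take $k=\overline\ff_p$. Suppose that $\xi^{[p]}=0$ for some $\xi\ne0$, and choose such a $\xi$ with minimal $|\xi|$. Put $e=e(\xi)$. If $pe>d$, then \eqref{key} gives $\xi=0$. As $p$ does not divide $d$, we must have $pe<d$. The coefficient of $t^{pe}$ in \eqref{key} now gives $(\xi')^{[p]}=0$. But $e<d\le(p-1)|\xi|$, so $|\xi'|<|\xi|$. This contradicts minimality.

Thus $\GG_{\Kb(n)}$ has no subgroup isomorphic to $\alpha_p$. An infinitesimal group over an algebraically closed field with this property is diagonalizable \cite[IV, \S3, 3.7]{DG70}.
\end{proof}

Propositions~\ref{seq} and \ref{lie}(1) together give the following.

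\begin{cor}\label{firstdeg}
If $h$ is finite, then $h+1$ is the least $j$ with $\kappa^j(X)\ne0$. If $h=\infty$, then all $\kappa^j(X)$ vanish and $C_{\CH}=0$, so the Chow motive $N$ is split.
\end{cor}

\section{Invertible Morava motives}\label{sec:inv}

In this section $n$ is an integer with $1\le n\le h$. We put $A=\Kb(n)$, $k=\overline\ff_p$, $b=b_n$ and $d=p^n-1$. Let $\Lambda(X)$ be the group of isomorphism classes of invertible $A$-motives over $F$ which become isomorphic to $\ta$ over $K$.

\begin{prop}\label{invertible}
The variety $X$ is $K(n)$-isotropic. The group $\Lambda(X)$ is isomorphic to the character group of $\GG_A$, and all its elements occur as summands of $N$. Every $A$-motive split by $K$ is a direct sum of elements of $\Lambda(X)$.
\end{prop}
\begin{proof}
All motives in this proof, except $\Mot(X)$, are assumed to be split by $K$. Let $\omega(M)=\Hom(\ta,M_K)$ be the representation dual to $A(M_K)$. Note that $z\in\omega(N)$. We first prove:
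\begin{itemize}
\item[$(*)$] If $\varphi\colon M\to M'$ kills $m\in\omega(M)$, then there is $\psi\colon N\to M$ with $\psi(z)=m$ and $(\varphi\psi)_K=0$.
\end{itemize}
By Lemma~\ref{const}(3), $\Hom(\Mot(X),M)$ is a free module over the local ring $A(X)$. Evaluation at $\eta$ identifies its reduction modulo $A^+(X)$ with $\omega(M)$. In suitable bases $\varphi$ has the matrix $\mathrm{diag}(1_s,\varphi')$, where $\varphi'$ has entries in $A^+(X)$. Over $A(X_K)$ this matrix is equivalent to a matrix of rank $s$ with entries in $k$. So its minors of size $s+1$ vanish there, that is, $\varphi'_K=0$. Hence $m$ lifts to $\psi\colon\Mot(X)\to M$ with $(\varphi\psi)_K=0$. By Lemma~\ref{const}(1),(2) we have $\psi(z)=\psi(\eta)=m$. Restricting $\psi$ to $N$ proves $(*)$. For $\varphi=0$ it says that every vector of $\omega(M)$ has the form $\psi(z)$.

Let $N_0=(X,\pi_0)$ be a summand of the $A$-motive $N$ with $\pi_0(z)=z$ and of minimal rank $r$. An endomorphism of $N_0$ fixing $z$ is invertible over $K$. Otherwise its Fitting projector, which is a polynomial in it, would lift by Lemma~\ref{const}(4) and give a smaller summand. By $(*)$, an endomorphism of $N_0$ which kills $z$ therefore vanishes over $K$. So the image of $\End(N_0)$ in $\End\omega(N_0)$ has dimension $r$.

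Multiplication by a class $a\in A^+(X)$ kills $z$, so $\pi_0a\pi_0$ vanishes over $K$. Proposition~\ref{hopf} applies to $N_0$ and now gives $\HH_A\simeq A((N_0)_K)$. Thus the diagonalizable group $\GG_A$ has exactly $r$ characters. The matrix coefficients of $N_0$ span $\HH_A$, so every character occurs in $\omega(N_0)$, and it occurs once. Comparing dimensions, we see that $\End(N_0)$ maps onto $\End_{\GG_A}\omega(N_0)=k^r$. Lifting projectors, we get $N_0=\bigoplus\LL_\chi$, where $\omega(\LL_\chi)$ is the character $\chi$.

Let $0\ne m\in\omega(M)$ be invariant, and let $0\ne l\in\omega(\LL_1)$. Choose $\psi\colon N_0\to M\otimes\LL_1$ with $\psi(z)=m\otimes l$. By equivariance the component of $z$ in $\omega(\LL_1)$ also maps to $m\otimes l$. The partial trace of the restriction $\LL_1\to M\otimes\LL_1$ is a morphism $\ta\to M$ representing a non-zero multiple of $m$. So all invariant vectors are rational. Applied to $M^\vee\otimes M'$, this shows that $\omega$ is full.

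In particular, $\ta$ is a summand of $N$. Hence $X$ is $A$-isotropic, which is the same as $K(n)$-isotropic. By Lemma~\ref{const}(4) the kernel of $\omega$ on endomorphisms is nil. So two motives with isomorphic representations are isomorphic, and the remaining assertions follow.
\end{proof}

As all elements of $\Lambda(X_L)$ occur in $N_L$, the map $\Lambda(X)\to\Lambda(X_L)$ is surjective for every $L/F$.

\begin{ntt}[A tower of fields]\label{tower}
By transfer and surjectivity, the extension $F(\mu_p)/F$ changes neither $\Lambda(X)$ nor $\kappa^{n+1}(X)$. If $\mu_p\subset F$, every element of order $p$ in $H^{n+1}(F)$ is a sum of symbols. So the finite group $\kappa^{n+1}(X)$ is killed by a finite tower over $F(\mu_p)$ with steps $L(X_\beta)/L$, where $\beta$ is a non-zero symbol of degree $n+1$ over $L$. Over the top field $\kappa^{n+1}$ vanishes by Corollary~\ref{finite}. Then $\Lambda$ is trivial there by Proposition~\ref{lie}(1).
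\end{ntt}

\begin{prop}\label{pic}
There is an isomorphism $\kappa^{n+1}(X)\to\Lambda(X)$, $\alpha\mapsto\LL_\alpha$, such that for every $L/F$ one has $(\LL_\alpha)_L\simeq\ta$ iff $\alpha_L=0$.
\end{prop}
\begin{proof}
Write $\kappa=\kappa^{n+1}(X)$ and $\Lambda=\Lambda(X)$, and let $W$ be the ring of Witt vectors of $k$. We first construct a natural $W$-linear map
$$\lambda_X\colon W\otimes\Lambda\to W\otimes\kappa.$$

Put $D=\BP{n}$ and $B=\BP{n-1}$. The snake lemma gives exact sequences
$$\Ker\big(B^j(N)\to B^j(N_K)\big)\to C_D^{j+d}\xrightarrow{v_n}C_D^j\to C_B^j\to0.$$
By Proposition~\ref{seq} the map $v_n$ here is bijective for $j<b$. By \ref{height} some power $I_n^m$ kills $C_\Omega$. Let $A'$ be the ungraded theory with coefficients $W[v_1,\dots,v_{n-1}]/I_n^m$ obtained from $D$ by $v_n\mapsto1$. Then
$$C_{A'}=W\otimes C_D/(v_n-1)=W\otimes\bigoplus_{b\le j<b+d}C_D^j.$$
Projection to degree $b$, followed by $C_D^b\to C_B^b=\kappa$, defines $\theta\colon C_{A'}\to W\otimes\kappa$. The module $C_{A'}$ is spanned over $W$ by the images of the $C_D^j$ with $j\ge b$, and $\theta$ kills those with $j>b$. Hence $\theta$ kills the submodule which is factored out in \eqref{CJ}. The induced map on $J_{A'}$ kills $J_{A'}^2$ for the same reason.

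The kernel of $A'\to A$ is nilpotent. So every $\LL\in\Lambda$ lifts, uniquely up to isomorphism, to an $A'$-motive which is trivial over $K$. Its matrix coefficient $g_\LL\in1+J_{A'}$ is multiplicative in $\LL$. We set $\lambda_X(\LL)=\theta(g_\LL-1)$. This does not depend on $m$. By the naturality of $\partial$, the map $\lambda_X$ commutes with field extensions. Also, if $X'$ carries another generically split upper motive of height at least $n$, then $\lambda_X$ and $\lambda_{X'}$ agree on $\Lambda(X)\cap\Lambda(X')$, because both agree with $\lambda_{X\times X'}$.

\emph{The case of a norm variety.} Let $N=R_\beta$ with $\beta$ of degree $n+1$. Its height $h$ is at most $n$, since $\beta\in\kappa^{n+1}(X_\beta)$. By Proposition~\ref{lie}(1) we have $J_{\CH}^{b_h}\ne0$, so $b_h$ is a multiple of $b_n$. Thus $h=n$. The group $\Lambda(X_\beta)$ is a non-trivial $p$-group whose elements occur in a motive of rank $p$. So it has order $p$.

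Consider the surjection $J_{A'}\to k\otimes J_{\CH}^b$ induced by $\theta$. Let $y\in J_D^j$ with $b\le j<b+d$, and let $0<i<n$. The degree of $v_iy$ is congruent to $b$ modulo $d$ only if it equals $b$, and in that case $v_iy$ vanishes in $J_{\CH}$. So this surjection factors through $J_A$, which is spanned by the elements $g_\LL-1$. Hence $\lambda_{X_\beta}\ne0$. Its source $W/p$ is a simple module, so $\lambda_{X_\beta}$ is injective.

\emph{The map $\lambda_X$ is bijective.} Let $0\ne x\in W\otimes\Lambda$. In the tower \ref{tower} let $L$ be the last field with $x_L\ne0$, and let $L(X_\beta)$ be the next one. As $W$ is flat, $x_L$ lies in $W\otimes(\Lambda(X_L)\cap\Lambda(X_\beta))$. By the previous case $\lambda_X(x)_L\ne0$. So $\lambda_X$ is injective.

At a step $L(X_\beta)/L$ of the tower the order of $\kappa^{n+1}$ drops at most by the factor $p$, by \ref{rost}. If it drops, then $\beta$ vanishes over $L(X)$, and $R_\beta$ splits over $L(X)$. Then $\Lambda(X_\beta)\subset\Lambda(X_L)$, so the order of $\Lambda$ drops at least by the factor $p$. Therefore $|\kappa|\le|\Lambda|$, and $\lambda_X$ is bijective.

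\emph{Removing $W$.} Equip $\Lambda$ and $\kappa$ with the subgroups of elements dying over $L$, for all $L/F$. Only finitely many pairs of subgroups occur. Since all $\lambda_{X_L}$ are bijective, $\lambda_X$ matches these subgroups. It is defined over $W(\ff_{p^s})$ for some $s$. Hence $\Lambda^{\oplus s}\simeq\kappa^{\oplus s}$ in the category of finite abelian groups with a finite family of subgroups. This category is idempotent complete and has finite endomorphism rings. So it satisfies the Krull--Schmidt theorem, and $\Lambda\simeq\kappa$ in it.
\end{proof}

\begin{cor}\label{isotropy}
For $m\ge1$ the variety $X$ is $K(m)$-isotropic iff $m\le h$.
\end{cor}
\begin{proof}
For $m\le h$ apply Proposition~\ref{invertible}. Let $m>h$ and take $n=h$. Since $\kappa^{n+1}(X)\ne0$, at some step $L(X_\beta)/L$ of the tower the symbol $\beta$ vanishes over $L(X)$. So $X_\beta$ has a zero-cycle of degree prime to $p$ over $L(X)$. The image of the push-forward $K(m)(X_L\times X_\beta)\to K(m)(X_L)$ is then an ideal containing a unit. If $X$ were $K(m)$-isotropic, $X_\beta$ would be so as well. But $K(m)(X_\beta)$ is spanned by classes of varieties of dimension $<p^m-1$. Their push-forwards to the point vanish in positive dimension and are divisible by $p$ in dimension $0$.
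\end{proof}

\section{Morava $K$-theory and projective homogeneous varieties}

\begin{ntt}[Upper motives]\label{upper}
Let $G$ be a semisimple group which becomes inner over a Galois extension of $p$-power degree. The Chow motives of projective $G$-homogeneous varieties with $\ff_p$-coefficients satisfy the Krull--Schmidt theorem. The upper motive $U(Z)$ is the indecomposable summand of $\Mot(Z)$ with non-zero $\CH^0$. One has $U(Z)\simeq U(Z')$ iff each of the two varieties has a zero-cycle of degree prime to $p$ over the function field of the other \cite[Section~2]{Ka13}. By \cite[Thm.~1.1]{Ka10} every indecomposable summand is a twist of some $U(Z)$, where $Z$ is a projective $G_L$-homogeneous variety over an intermediate field $L$ of the Galois extension.

Transitive permutation modules of a $p$-group over $\ff_p$ are indecomposable. So if the Galois group acts trivially on the geometric Chow groups of the summand, then $L$ is the base field.
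\end{ntt}

\begin{prop}\label{reduction}
Let $M$ be a direct summand of the Chow motive of a projective variety $Y$ homogeneous under a semisimple group $G$. Assume that the $K(0)$-motive $M$ is split. Then there is a generically split upper motive $N=(X,\pi)$ such that $M_{F(X)}$ is split and a twist of $N$ is a summand of a tensor power of $M$.
\end{prop}
\begin{proof}
The Galois group acts trivially on $\CH(M_{\Fb})$. Choose an extension $F'/F$ of degree prime to $p$ over which $G$ is as in \ref{upper}. We first work over $F'$ with $\ff_p$-coefficients, and write $M'$ for the corresponding motive.

Let $\mathcal S$ be the set of finite products $Z$ of projective $G_{F'}$-homogeneous varieties such that a twist of $U(Z)$ is a summand of $(M')^{\otimes m}$ for some $m\ge0$. This set is closed under products. There are only finitely many projective $G_{F'}$-homogeneous varieties. So some $X'\in\mathcal S$ has a morphism to every member of $\mathcal S$. Put $U=U(X')$.

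Let $T$ be $M'$ or $U$. By \ref{upper} every indecomposable summand of $T\otimes U$ is a twist of $U(Z)$ with $Z\in\mathcal S$. It is a summand of $\Mot(Y\times X')$ or of $\Mot(X'\times X')$, and it acquires a Tate summand over $F'(Z)$. So $X'$ has a zero-cycle of degree prime to $p$ over $F'(Z)$, and $U(Z)\simeq U$. Thus $T\otimes U$ is a sum of $\rk T$ twists of $U$.

Let $\nu$ denote the number of Tate summands over $F'(X')$. Every other indecomposable summand is a twisted summand of a variety without zero-cycles of degree prime to $p$. Hence $\nu$ is multiplicative. We get $\nu(T)\nu(U)=\rk T\cdot\nu(U)$, and $\nu(U)\ge1$. So $M'$ and $U$ split over $F'(X')$.

Next we descend $U$. Let a twist of $U$ be a summand of $(M')^{\otimes m}$. Let $\mathcal O$ be the image of $\End(M^{\otimes m})$ in $\End(M^{\otimes m}_{\Fb})$, which is a product of matrix rings over $\zz_{(p)}$. By transfer $\mathcal O$ has finite index and does not change over $F'$. The projector defining $U$ gives an idempotent of $\mathcal O/p$, which lifts to $\mathcal O\otimes\zz_p$. Idempotent matrices over $\zz_{(p)}$ are dense among those over $\zz_p$, so it lifts to $\mathcal O$. By Rost nilpotence we obtain a twisted summand $N$ of $M^{\otimes m}$ with $N_{F'}/p\simeq U$.

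Let $X$ be the Weil restriction $R_{F'/F}X'$. It is a projective homogeneous variety, and there is a morphism $X_{F'}\to X'$. Put $L=F'(X')$ and $L\otimes_FF'=\prod L_i$. The motive $N/p$ splits over $L$. So $U$ splits over each $F'$-algebra $L_i$, and $X'_{L_i}$ has a closed point of degree prime to $p$. Taking Weil restrictions of these points, we find a zero-cycle of degree prime to $p$ on $X_L$. Therefore $U\simeq U(X_{F'})$.

Lift the inclusion and the projection of this summand to $\zz_{(p)}$-coefficients and take their norms to $F$. We get morphisms $N\to\Mot(X)\to N$ whose composite acts on $\CH^0(N_{\Fb})=\zz_{(p)}$ by a unit. As $U$ is indecomposable, the composite is invertible on $U$, hence on $N_{\Fb}$. By the Cayley--Hamilton theorem and Rost nilpotence it is invertible on $N$. So $N$ is a summand of $\Mot(X)$ with $\CH^0(N)\ne0$.

Finally, $M/p$ and $N/p$ split over $F'(X)$. By transfer and Nakayama's lemma all geometric cycles on $M$, $N$ and their duals are defined over $F(X)$. By \ref{motives} both motives split over $F(X)$.
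\end{proof}

\begin{thm}\label{main}
Let $p$ be a prime, $F$ a field of characteristic $0$, and $n\ge1$. Let $M$ be a Chow motive over $F$ with $\zz_{(p)}$-coefficients of one of the following kinds:
\begin{itemize}
\item[(a)] a generically split upper motive of a variety $X$, for example the motive of a generically split variety;
\item[(b)] a direct summand of the motive of a projective homogeneous variety, such that the $K(0)$-motive $M$ is split.
\end{itemize}
Then the following holds.
\begin{enumerate}
\item The $K(n)$-motive $M$ is split iff $\kappa^j(M)=0$ for all $j\le n+1$. The Chow motive $M$ is split iff $\kappa^j(M)=0$ for all $j$.
\item Assume that the $K(n-1)$-motive $M$ is split. Then $\kappa^{n+1}(M)$ is finite. For every $L/F$ the $K(n)$-motive $M_L$ is split iff all classes of $\kappa^{n+1}(M)$ vanish over $L$.
\item Under the same assumption there is an injective homomorphism $\alpha\mapsto\LL_\alpha$ from $\kappa^{n+1}(M)$ to the group of invertible $\Kb(n)$-motives, with $(\LL_\alpha)_L\simeq\ta$ iff $\alpha_L=0$. The $\Kb(n)$-motive $M$ is a direct sum of motives $\LL_\alpha$, and the classes $\alpha$ which occur generate $\kappa^{n+1}(M)$.
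\item In case {\rm(a)} the $K(n)$-motive $M$ is split iff the $K(n+1)$-motive of $X$ has a Tate summand.
\end{enumerate}
\end{thm}
\begin{proof}
In case (a) put $N=M$. In case (b) take $N$ from Proposition~\ref{reduction}. For every theory $A$ and every $L/F$, the $A$-motive $M_L$ is split iff $N_L$ is. Indeed, if $M_L$ is split, then $N_L$ is a summand of a split motive and satisfies Lemma~\ref{splitcrit}(b). The converse is Lemma~\ref{splitcrit}(d). In particular, $\kappa^j(M)=\kappa^j(N)=\kappa^j(X)$.

(1) follows from \eqref{hsplit} and Corollary~\ref{firstdeg}.

(2) The assumption means $n\le h$. Apply Corollary~\ref{finite}, and then (1) over $L$.

(3) follows from Propositions~\ref{invertible} and \ref{pic}. The classes which occur generate the group, because all $\LL_\alpha$ occur in $N$, and hence in a tensor power of $M$.

(4) follows from \eqref{hsplit} and Corollary~\ref{isotropy}.
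\end{proof}

\begin{rem}
Some extension of coefficients in (3) is necessary. For odd $p$ and a symbol $\beta$ of degree $n+1$, the $K(n)$-motive $R_\beta$ has an indecomposable summand of rank $p-1$ \cite[Section~6]{Se14}. The isomorphism $\lambda_X$ over $W$ is canonical, but the map $\alpha\mapsto\LL_\alpha$ involves a choice. We do not compare it with the construction of \cite{LS25} for classes modulo $2$.
\end{rem}

\begin{example}
Let $X$ be the variety of Borel subgroups of a simple group $G$ of inner type. It is generically split. The group $\kappa^2(X)$ is generated by the $p$-components of the Tits algebras \cite{MT95}. If the Tits algebras are split, $\kappa^3(X)$ is generated by the $p$-component of the Rost invariant \cite[Part~II, \S9]{GMS03}. So the cases $n=1,2$ of Theorem~\ref{main}(1) recover the $p$-local criteria of \cite{Pa94} and \cite{Se14}.

Let $G$ have type $\mathrm E_8$ and $p=2$. Then $\HH_{\CH}/2$ is a quotient of the Chow ring of the split group modulo $2$, which has generators of degrees $3,5,9,15$ \cite{PSZ08}. By Corollary~\ref{finite} and Proposition~\ref{lie}(1), a finite $b_h=2^h-1$ must be one of these degrees. Hence $h\in\{2,4,\infty\}$. This gives the statement of \cite{Se14} on $\mathrm E_8$. For $h=4$ the sequence \eqref{mainseq} yields a non-zero invariant of degree $5$; such an invariant was first constructed in \cite{Se16}.
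\end{example}

\section{Geometrically split motives}

The conjecture of \cite{LS25} concerns all Chow motives which split over $\Fb$. Over a field of cohomological dimension $1$ containing all roots of unity, it predicts that such a motive is $K(1)$-split as soon as it is $K(0)$-split. We show that this fails. Thus Theorem~\ref{main} does not extend to all geometrically split motives.

\begin{thm}\label{counter}
Let $p=2$ and $F=\cc((t))$. There is a Chow motive over $F$ with integral coefficients which splits over $F(\sqrt t)$, whose $K(0)$-motive is split, and whose $K(1)$-motive is not split, even with coefficients in $\ff_2$ or $\overline\ff_2$.
\end{thm}
\begin{proof}
In this proof Chow groups are integral. Let $C\subset\mathbb P^2_\cc$ be a smooth quartic $f=0$, and let $S_0$ be the del Pezzo surface $w^2=f$. The group $\Gamma=\{1,\sigma\}$ acts on $S_0$ by $w\mapsto-w$, with fixed locus $C$. Let $S$ be the surface $tw^2=f$ over $F$, and put $E=F(\sqrt t)$. Then $S_E=(S_0)_E$, and the Galois group of $E/F$ acts diagonally through $\Gamma$.

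The surface $S_0$ is a blow-up of the plane in seven points, so its motive is split. The involution $\sigma$ fixes the canonical class $c$ and acts by $-1$ on $c^\perp\subset\Pic S_0$. Let $e$ be an exceptional curve. Then $e\cdot c=-1$, and $e-\sigma e\in c^\perp$ has square $-6$, so it is primitive. Choosing a complement $R$ to it in $c^\perp$, we get
$$\Pic S_0=\zz e\oplus\zz\sigma e\oplus R,\qquad\rk R=6,\qquad\sigma|_R=-1.$$
The projector onto $\zz e\oplus\zz\sigma e$ is the norm of the projector onto $\zz e$, so it is rational. The projectors onto $\CH^0$ and $\CH^2$ are rational because $S(F)\ne\emptyset$. Hence the projector onto $R$ is rational. By Rost nilpotence for geometrically rational surfaces \cite{Gi10} it comes from a summand $M$ of $\Mot(S)$.

We show that $M\otimes M$ has the required properties. It splits over $E$. The Galois group acts trivially on $R\otimes R$, so its $K(0)$-motive is split. Suppose that its $K(1)$-motive is split, with any of the above coefficients. By Nakayama's lemma all classes in $K(1)((M\otimes M)_E)$ are rational. Setting $v_1=1$ identifies $K(1)$ with $K^0\otimes\zz_{(2)}$ as a presheaf of rings \cite[Section~4]{SS21}, compatibly with the topological filtration. The second Chern class of an element of filtration $2$ is minus its leading term. Therefore every element of $R\otimes R$ has an odd multiple which is the class of a cycle on $S\times S$. Take the closure of such a cycle over $\cc[[\sqrt t]]$ and pass to the special fibre. We conclude:
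\begin{itemize}
\item[$(**)$] Every element of $R\otimes R$ has an odd multiple which is the class of a $\Gamma$-invariant cycle on $S_0\times S_0$.
\end{itemize}

We refute $(**)$ by means of Borel equivariant cohomology with coefficients $\ff_2$. Write $H^*(B\Gamma)=\ff_2[u]$. The spectral sequence
$$H^i(\Gamma,H^j(S_0))\Rightarrow H^{i+j}_\Gamma(S_0)$$
has non-zero rows only for $j=0,2,4$. A fixed point gives a retraction onto the row $0$ and an equivariant class generating the row $4$. So the spectral sequence degenerates.

Lift a basis $a_1,\dots,a_6$ of $R$ to classes $\tilde a_i\in H^2_\Gamma(S_0)$ which vanish at a point of $C$. Since $a_i\cdot C=0$, we have $\tilde a_i|_C=u\alpha_i$ with $\alpha_i\in H^1(C)$. The module $R/2$ is a trivial direct summand of $H^2(S_0)$. By degeneration, no non-zero linear combination of the $\tilde a_i$ is killed by a power of $u$. By the localization theorem the kernel of the restriction to $C$ is $u$-power torsion. So the $\alpha_i$ are linearly independent. As $C$ has genus $3$, they form a basis of $H^1(C)$.

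Let $Z$ be a $\Gamma$-invariant cycle with class $\sum m_{ij}\,a_i\times a_j$. By the spectral sequence for $S_0\times S_0$, its equivariant class differs from $\sum m_{ij}\,\tilde a_i\times\tilde a_j$ by classes pulled back from the two factors. Restrict it to $C\times C$, and let $\delta\in H^2(C\times C)$ be the coefficient of $u^2$. The K\"unneth component of $\delta$ in $H^1(C)\otimes H^1(C)$ is then $\sum m_{ij}\,\alpha_i\otimes\alpha_j$.

On the other hand, the restriction comes from the equivariant Chow ring
$$\CH_\Gamma(C\times C)=\CH(C\times C)[x]/(2x),$$
and $x$ maps to $u^2$. So $\delta$ is the class of a divisor. By $(**)$ the N\'eron--Severi group of $C\times C$ maps onto $H^1(C)\otimes H^1(C)\simeq\ff_2^{36}$. This is impossible, since its rank is at most $h^{1,1}(C\times C)=20$.
\end{proof}

\end{document}
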